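\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}
\DeclareMathOperator{\vol}{vol}
\newcommand{\E}{\mathbb E}
\numberwithin{equation}{section}

\title{A Hausdorff moment sequence related to the maximal sections of the unit ball in $\ell_p^n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that for $2<p<\infty$ every central hyperplane section of the unit ball $B_p^n$ of $\ell_p^n$ has volume at most
$$
\max\left\{2^{1/2-1/p},\ \sqrt{\frac{6\,\Gamma(1+1/p)^3}{\pi\,\Gamma(1+3/p)}}\right\}\vol_{n-1}(B_p^{n-1}).
$$
For each $p$ this is the best constant independent of $n$. For $p\ge p_0=26.265..$ it is attained by the hyperplane $x_1=x_2$, which extends Ball's cube slicing theorem to its full range. For $p<p_0$ it is approached by the diagonal sections as $n\to\infty$. We also find the best constant for the complex ball. The proofs start from a Hausdorff moment sequence defined by the Gamma function.
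\end{abstract}

\noindent 2020 {\em Mathematics Subject Classification}: primary 52A40; secondary 33B15, 44A60.

\noindent Keywords: gamma function, Hausdorff moment sequence, hyperplane section.

\section{Introduction and results}

The unit ball $B_p^n=\{x\in\mathbb R^n\mid \sum|x_i|^p\le1\}$ has the volume
$$
\Omega_{n,p}=\frac{(2\Gamma(1+1/p))^n}{\Gamma(1+n/p)}.
$$
Berg and Pedersen \cite{B:P} explained the monotonicity properties of the Euclidean volumes $\Omega_{n,2}$ by writing expressions in the Gamma function as integrals with respect to positive measures. In particular they found that $\Omega_{n,2}^{1/(n\ln n)}$, $n\ge2$, is a {\it Hausdorff moment sequence}, that is, the sequence of moments of a positive measure on $[0,1]$. Here we apply the same principle to the volumes of the sections of $B_p^n$, for which there is no closed formula. For a unit vector $a\in\mathbb R^n$, $n\ge 2$, put
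\begin{equation}\label{eq:A}
A_p(a)=\frac{\vol_{n-1}(B_p^n\cap a^\perp)}{\Omega_{n-1,p}}.
\end{equation}

Meyer and Pajor \cite{M:P} proved that the coordinate sections are maximal for $1\le p\le2$ and minimal for $p\ge2$. Koldobsky \cite{K} proved that the diagonal section is minimal for $0<p<2$. This leaves the problem of the maximal sections for $p>2$, which is discussed in the survey \cite{N:T}.

For $p=\infty$ Ball \cite{Ba} showed that the maximum is $\sqrt2$, attained at
$$a^{(2)}=(1,1,0,\ldots,0)/\sqrt2.$$
For finite $p$ there are two competitors. One has $A_p(a^{(2)})=2^{1/2-1/p}$, while the diagonal $a^{(n)}=(1,\ldots,1)/\sqrt n$ satisfies
\begin{equation}\label{eq:C}
\lim_{n\to\infty}A_p(a^{(n)})=C_p:=\sqrt{\frac{6\,\Gamma(1+1/p)^3}{\pi\,\Gamma(1+3/p)}}.
\end{equation}
Oleszkiewicz \cite{O} discovered that $C_p$ is the larger number for $2<p<p_0$, where $p_0=26.265..$ is the only solution in $]2,\infty[$ of $C_p=2^{1/2-1/p}$.

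Eskenazis, Nayar and Tkocz \cite{E:N:T} proved that $a^{(2)}$ is maximal for $p\ge10^{15}$. K\"onig \cite{Ko} obtained the bound $2^{1/2-1/p}$ for $p\ge p_0$, and a Gaussian bound for $20<p<p_0$, under two restrictions: all $|a_i|\le1/\sqrt2$, and $p$ is not too close to an even integer. To our knowledge the best dimension-free upper bound for \eqref{eq:A} has not been found for any $p$ with $2<p<10^{15}$.

Our main result determines it for all $p$. Let
$$
M_p=\max\{2^{1/2-1/p},C_p\}.
$$

\begin{thm}\label{thm:1}
Let $2<p<\infty$ and $n\ge2$. Every unit vector $a\in\mathbb R^n$ satisfies
\begin{equation}\label{eq:main}
A_p(a)\le M_p.
\end{equation}
For $p\ge p_0$ equality holds if and only if $a=a^{(2)}$ up to signs and the order of the coordinates. For $p<p_0$ the inequality is strict, but $A_p(a^{(n)})\to M_p$ as $n\to\infty$.
\end{thm}

\begin{cor}
The volume of the largest central hyperplane section of $B_p^n$ equals $2^{1/2-1/p}\Omega_{n-1,p}$ for all $n\ge2$ when $p\ge p_0$. It is asymptotic to $C_p\Omega_{n-1,p}$ as $n\to\infty$ when $2<p<p_0$.
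\end{cor}

As in \cite{Ba}, the proof distinguishes whether or not some $|a_i|$ exceeds $1/\sqrt2$. If none does, H\"older's inequality reduces the problem to an estimate for
\begin{equation}\label{eq:H}
H_p(s)=\frac{\Gamma(1+1/p)}{\pi}\sqrt s\int_{-\infty}^\infty|\gamma_p(t)|^s\,dt,
\quad
\gamma_p(t)=\int_0^\infty\frac{e^{-x^p}\cos(tx)}{\Gamma(1+1/p)}\,dx.
\end{equation}

\begin{thm}\label{thm:2}
For $2<p<\infty$ we have $H_p(2)=2^{1/2-1/p}$ and
\begin{equation}\label{eq:Hineq}
H_p(s)<C_p+\frac{\sqrt{2/s}}{s-1}\left(2^{1/2-1/p}-C_p\right),\quad s>2.
\end{equation}
In particular $H_p(s)<M_p$ for $s>2$.
\end{thm}

We compare the level sets of $\gamma_p$ with those of a Gaussian, an idea due to Nazarov and Podkorytov \cite{N:P}. The comparison is made possible by the fact that the quotients of consecutive normalized moments of $e^{-|x|^p}$ form a Hausdorff moment sequence. This yields a functional equation with a positive kernel, which replaces all asymptotic analysis of $\gamma_p$.

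For the cube, a large coordinate is dealt with by a projection. For finite $p$ that argument loses a factor $2^{1/p}$, and we use the following result instead. For $a\neq0$ let $N_p(a)=|a|/A_p(a/|a|)$, where $|a|$ is the Euclidean norm.

\begin{thm}\label{thm:3}
Let $2<p<\infty$ and $a'\in\mathbb R^{n-1}$. Then $N_p(x,a')^p-x^p$ is a non-decreasing function of $x>0$.
\end{thm}

Finally let $B_p^n(\mathbb C)$ be the unit ball of complex $\ell_p^n$. For a unit vector $a\in\mathbb C^n$ put
$$
A_p^{\mathbb C}(a)=\frac{\vol_{2n-2}\{z\in B_p^n(\mathbb C)\mid\sum a_iz_i=0\}}{\vol_{2n-2}(B_p^{n-1}(\mathbb C))}.
$$
Oleszkiewicz and Pe{\l}czy\'nski \cite{O:P} proved that $A_\infty^{\mathbb C}(a)\le2$, with equality at $a^{(2)}$. Jakimiuk and K\"onig \cite{J:K} showed that for finite $p>2$ the diagonal does better than $a^{(2)}$ in high dimensions. We prove that it gives the best constant.

\begin{thm}\label{thm:4}
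Let $2<p<\infty$ and $n\ge 2$. Every unit vector $a\in\mathbb C^n$ satisfies
\begin{equation}\label{eq:complex}
A_p^{\mathbb C}(a)<\frac{2\,\Gamma(1+2/p)^2}{\Gamma(1+4/p)},
\end{equation}
and the right-hand side is the limit of $A_p^{\mathbb C}(a^{(n)})$.
\end{thm}

\section{Properties of the function $\gamma_p$}

We fix $p\in\left]2,\infty\right[$ and begin with some notation. The words increasing and decreasing are used in the weak sense. Let $Y,Y_1,Y_2,\ldots$ be independent random variables with the density
$$
f(x)=c\,e^{-|x|^p},\qquad c=\frac1{2\Gamma(1+1/p)}.
$$
Their characteristic function is $\gamma_p$, and $\E Y^{2k}=\Gamma((2k+1)/p)/\Gamma(1/p)$. With $\sigma^2=\E Y^2$ we have
\begin{equation}\label{eq:Csigma}
C_p=\frac1{\sqrt{2\pi}\,\sigma c}.
\end{equation}

Two elementary facts will be used repeatedly. The first is Chebyshev's inequality: under a probability measure on the line, two functions which are monotonic in the same sense have non-negative covariance. The second is the monotone l'H\^opital rule, cf. \cite[Theorem 1.25]{A:V:V}: if $h>0$ and $g/h$ is monotonic, then $\int_0^xg\big/\int_0^xh$ is monotonic in the same sense.

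For completeness we first verify what we need about the constants.

\begin{lemma}\label{lem:const}
We have $C_p>1$. There is $p_0>2$ such that $C_p-2^{1/2-1/p}$ is positive for $2<p<p_0$, zero for $p=p_0$ and negative for $p>p_0$.
\end{lemma}

{\it Proof.} Put $z=1/p$ and $\psi=\Gamma'/\Gamma$. The function
$$
g(z)=\ln C_p^2=\ln(6/\pi)+3\ln\Gamma(1+z)-\ln\Gamma(1+3z)
$$
vanishes at $z=1/2$, and $g'(z)=3\psi(1+z)-3\psi(1+3z)<0$ for $z>0$. Hence $C_p>1$. By the multiplication formula
$$
g''(z)=2\psi'(z+1)-\psi'(z+1/3)-\psi'(z+2/3)<0.
$$
So $h(z)=g(z)-(1-2z)\ln2$ is strictly concave. Since $h(0)=\ln(3/\pi)<0$, $h(1/2)=0$ and $h'(1/2)=2\ln2-2<0$, it has exactly one zero in $]0,1/2[$, where it changes from negative to positive. $\quad\square$

\medskip
We use the variable $u=\sigma^2t^2/2$ and write
\begin{equation}\label{eq:Phi}
\gamma_p(t)=\Phi(u)=\sum_{k=0}^\infty m_k\frac{(-u)^k}{k!},\qquad
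m_k=\frac{\E Y^{2k}}{(2k-1)!!\,\sigma^{2k}}.
\end{equation}
Note that $m_0=m_1=1$. We put $\Psi=-\Phi'$.

\begin{lemma}\label{lem:Haus}
The sequence $m_{k+1}/m_k$, $k\ge0$, is the moment sequence of the probability measure $\nu$ on $]0,1[$ with density proportional to $r^{1/2}(1-r^{p/2})^{-2/p}$. The function $\Phi$ is entire, and
\begin{equation}\label{eq:delay}
\Phi'(u)=-\int_0^1\Phi(ru)\,d\nu(r),\qquad
\Psi'(u)=-\int_0^1\Psi(ru)\,r\,d\nu(r).
\end{equation}
\end{lemma}

{\it Proof.} We have
$$
\frac{m_{k+1}}{m_k}=\frac{\Gamma((2k+3)/p)}{p\,\sigma^2\,\Gamma(1+(2k+1)/p)},
$$
while the substitution $v=r^{p/2}$ gives
$$
\int_0^1r^{k+1/2}(1-r^{p/2})^{-2/p}\,dr=\frac2p\,\frac{\Gamma(1-2/p)\,\Gamma((2k+3)/p)}{\Gamma(1+(2k+1)/p)}.
$$
The two sequences are proportional and $m_1/m_0=1$, which proves the first assertion. It follows that $0<m_k\le1$, so $\Phi$ is entire. The first equation in \eqref{eq:delay} is obtained by comparing coefficients, and the second by differentiating the first. $\quad\square$

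\medskip
In the language of \cite{G:R}, Lemma~\ref{lem:Haus} says that the zero bias transform of $Y$ is $Y$ multiplied by an independent factor with values in $]0,1[$.

\begin{lemma}\label{lem:logconc}
Let $\mu\ne0$ be a finite positive measure on $]0,1[$, and let $F$ be a smooth function satisfying $F'(u)=-\int F(ru)\,d\mu(r)$. Assume that $F>0$ on $[0,b[$. Then $L=-\ln F$ satisfies $L'>0$ and $L''>0$ on $[0,b[$, and $F(ru)/F(u)$ is increasing there for each $r\in\left]0,1\right[$.
\end{lemma}

{\it Proof.} We have $L'(u)=\int e^{L(u)-L(ru)}\,d\mu(r)>0$, hence
$$
L''(u)=\int\bigl(L'(u)-rL'(ru)\bigr)e^{L(u)-L(ru)}\,d\mu(r).
$$
In particular $L''(0)>0$. If $u$ were the first zero of $L''$, then $L'(u)\ge L'(ru)>rL'(ru)$ for $0<r<1$, and the formula would give $L''(u)>0$. Thus $L''>0$ throughout. Finally, $L'(u)-rL'(ru)>0$ is the logarithmic derivative of $F(ru)/F(u)$. $\quad\square$

\medskip
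Let $[0,u_0[$ be the largest interval of this form on which $\Phi>0$, where $u_0=\infty$ is allowed. By \eqref{eq:delay} also $\Psi>0$ on $[0,u_0[$, so Lemma~\ref{lem:logconc} applies to both functions. Therefore $\ell=-\ln\Phi(u)$ is a strictly convex increasing bijection of $[0,u_0[$ onto $[0,\infty[$, with derivative $1$ at the origin. We denote its inverse by $u=U(\ell)$. Then $0<U(\ell)<\ell$ for $\ell>0$, and $U'(\ell)=\Phi(u)/\Psi(u)$ decreases strictly from the value $1$.

\begin{lemma}\label{lem:level}
The function
$$
Q(\ell)=\frac{\sqrt\ell-\sqrt{U(\ell)}}{e^\ell-1-\ell}
$$
is positive and strictly decreasing on $]0,\infty[$.
\end{lemma}

{\it Proof.} For $0<u<u_0$ we get from \eqref{eq:delay}
$$
\frac{1-\Psi(u)}{1-\Phi(u)}=\int_0^1\frac{1-\Phi(ru)}{1-\Phi(u)}\,d\nu(r)
=\int_0^1\frac{\int_0^ur\Psi(rv)\,dv}{\int_0^u\Psi(v)\,dv}\,d\nu(r).
$$
This is less than $1$. It is increasing in $u$ by the l'H\^opital rule, because $\Psi(rv)/\Psi(v)$ is increasing. Since $e^\ell=1/\Phi(u)$, we have
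$$
\frac{1-U'(\ell)}{e^\ell-1}=\frac{\Phi(u)}{\Psi(u)}\left(1-\frac{1-\Psi(u)}{1-\Phi(u)}\right),
$$
which is a product of two positive decreasing functions. By the l'H\^opital rule again, $(\ell-U(\ell))/(e^\ell-1-\ell)$ is positive and decreasing. We obtain $Q$ by dividing it by the strictly increasing function $\sqrt\ell+\sqrt{U(\ell)}$. $\quad\square$

\begin{lemma}\label{lem:tail}
For $u\ge u_0$ we have $|\Phi(u)|\le e^{-3/2}$.
\end{lemma}

{\it Proof.} Put
$$
S(x)=\frac{\sin x}x,\qquad T(x)=-\frac{3S'(x)}x=\frac{3(\sin x-x\cos x)}{x^3}.
$$
Both functions equal $1$ at the origin and tend to $0$ at infinity. Their positive critical points are the zeros of the Bessel functions $J_{3/2}$ and $J_{5/2}$ respectively. The smallest of these are $4.4934..$ and $5.7634..$, see \cite[Table 10.6]{A:S}. At a positive critical point of $S$ we have $\tan x=x$, so $|S(x)|=(1+x^2)^{-1/2}$. At a positive critical point of $T$ we have $(3-x^2)\sin x=3x\cos x$, so $T(x)=S(x)$ and $|T(x)|=3(x^4+3x^2+9)^{-1/2}$. Consequently
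\begin{equation}\label{eq:ST}
S(x)>-0.218,\qquad T(x)>-0.087,\qquad x\ge 0.
\end{equation}

The density $f$ is the mixture of the uniform densities on $[-y,y]$ with respect to the probability measure $d\rho(y)=-2yf'(y)\,dy$ on $]0,\infty[$. We have
$$
\int y^{-1}\,d\rho=2c,\qquad\int y^2\,d\rho=3\sigma^2,\qquad\int y^4\,d\rho=5\,\E Y^4,
$$
and
$$
\Phi(u)=\int S(ty)\,d\rho(y),\qquad\Psi(u)=\frac1{3\sigma^2}\int T(ty)\,y^2\,d\rho(y).
$$
Using \eqref{eq:ST}, \eqref{eq:Csigma} and $C_p>1$, we obtain for all $u>0$
\begin{equation}\label{eq:three}
\Phi(u)>-0.218>-e^{-3/2},\qquad\Phi'(u)<0.087,\qquad|\Phi(u)|\le\frac{2c}t\le\frac1{\sqrt{\pi u}}.
\end{equation}
Moreover $5\,\E Y^4\ge(3\sigma^2)^2$ by the Cauchy--Schwarz inequality, so $\int r\,d\nu(r)=m_2\ge3/5$.

It remains to bound the positive values of $\Phi$ on $[u_0,\infty[$, if there are any. Since $\Phi(u_0)=0$ and $\Phi$ tends to $0$ at infinity, the largest of them is taken at a point $u$ where $\Phi'(u)=0$. At this point \eqref{eq:delay} and \eqref{eq:three} give
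$$
\Phi(u)=\int_0^1\bigl(\Phi(u)-\Phi(ru)\bigr)\,d\nu(r)\le0.087\,u\int_0^1(1-r)\,d\nu(r)\le\frac25\cdot0.087\,u.
$$
Multiplying by $\Phi(u)^2\le1/(\pi u)$, we find
$$
\Phi(u)^3\le\frac{0.174}{5\pi}<0.0111<e^{-9/2}.\quad\square
$$

\medskip
{\bf Proof of Theorem~\ref{thm:2}.} By Plancherel's theorem
$$H_p(2)=\frac{\sqrt2}{c}\int_{-\infty}^\infty f(x)^2\,dx=2^{1/2-1/p}.$$
For $s\ge2$ put
$$
I_1(s)=\int_0^{u_0}\Phi(u)^s\,d\sqrt u,\qquad I_2(s)=\int_{u_0}^\infty|\Phi(u)|^s\,d\sqrt u,
$$
$$
G(s)=\int_0^\infty e^{-su}\,d\sqrt u=\frac12\sqrt{\frac\pi s}.
$$
From \eqref{eq:H} and \eqref{eq:Csigma} we have $H_p(s)=C_p(I_1(s)+I_2(s))/G(s)$. With $D=G-I_1$ this reads
\begin{equation}\label{eq:split}
H_p(s)-C_p=C_p\,\frac{I_2(s)-D(s)}{G(s)}.
\end{equation}

We substitute $u=U(\ell)$ in $I_1$ and integrate by parts. This gives
$$
D(s)=s\int_0^\infty e^{-s\ell}\bigl(\sqrt\ell-\sqrt{U(\ell)}\bigr)\,d\ell=\frac1{s(s-1)}\int_0^\infty Q\,d\pi_s,
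$$
where
$$
d\pi_s(\ell)=s^2(s-1)e^{-s\ell}(e^\ell-1-\ell)\,d\ell
$$
is a probability measure. Let $s>2$. The density of $\pi_s$ with respect to $\pi_2$ is strictly decreasing, and so is $Q$ by Lemma~\ref{lem:level}. Chebyshev's inequality is then strict and gives $\int Q\,d\pi_s>\int Q\,d\pi_2$, that is,
\begin{equation}\label{eq:D}
D(s)>\frac2{s(s-1)}D(2).
\end{equation}
On the other hand
$$
\frac{s(s-1)}2=\left(1+\frac{s-2}2\right)\bigl(1+(s-2)\bigr)\le e^{3(s-2)/2},
$$
so Lemma~\ref{lem:tail} yields
\begin{equation}\label{eq:I2}
I_2(s)\le e^{-3(s-2)/2}I_2(2)\le\frac2{s(s-1)}I_2(2).
\end{equation}
Inserting \eqref{eq:D} and \eqref{eq:I2} in \eqref{eq:split}, we get
$$
H_p(s)-C_p<\frac2{s(s-1)}\,\frac{G(2)}{G(s)}\,\bigl(H_p(2)-C_p\bigr),
$$
which is \eqref{eq:Hineq}. The right-hand side of \eqref{eq:Hineq} is a convex combination of $C_p$ and $2^{1/2-1/p}$, hence at most $M_p$. $\quad\square$

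\section{Properties of the function $N_p$}

For $a\ne0$ let $f_a$ be the density of $\sum a_iY_i$. It is even and positive, and it is log-concave by Pr\'ekopa's theorem \cite{P} that convolutions of log-concave functions are log-concave. For a unit vector $a$, integration over the level sets of the norm gives the well-known formula
$$
f_a(0)=c^n\int_{a^\perp}e^{-\sum|y_i|^p}\,dy=c^n\,\Gamma\!\left(1+\frac{n-1}p\right)\vol_{n-1}(B_p^n\cap a^\perp).
$$
Thus
\begin{equation}\label{eq:dens}
A_p(a)=\frac{f_a(0)}c\quad\mbox{for }|a|=1,\qquad N_p(a)=\frac c{f_a(0)}\quad\mbox{for }a\ne0.
\end{equation}
These quantities do not depend on the signs or the order of the $a_i$, and coordinates equal to zero may be omitted.

The next lemma states that $f_a(t)$ is a log-convex function of $t^p$.

\begin{lemma}\label{lem:logconvex}
Let $a\ne0$ and $W=-\ln f_a$. Then $W'(t)/t^{p-1}$ is decreasing on $]0,\infty[$.
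\end{lemma}

{\it Proof.} We may assume that all $a_i>0$. We may also assume $n\ge2$, since for $n=1$ the function is constant. Put
$$
V_i(y)=|y/a_i|^p,\qquad q_i(y)=p\,a_i^{-p}|y|^{p-2},
$$
so that $V_i'(y)=yq_i(y)$ and $V_i''(y)=(p-1)q_i(y)$. Fix $t>0$. Let $\E_t$ denote expectation with respect to the probability measure on the hyperplane $\sum y_i=t$ with density proportional to $\exp(-\sum V_i(y_i))$. We claim that
\begin{equation}\label{eq:corr}
\E_ty_i\ge0,\qquad\E_ty_i\;\E_tq_i(y_i)\le\E_tV_i'(y_i).
\end{equation}

Indeed, the law of $y_i$ has density proportional to $\exp(-V_i(y)-\omega(t-y))$, where $e^{-\omega}$ is the density of $\sum_{j\ne i}a_jY_j$. Hence the conditional mean of $y_i$ given $|y_i|=r$ is
$$
\kappa(r)=r\tanh\frac{\omega(t+r)-\omega(t-r)}2.
$$
Since $\omega$ is even and convex, the derivative of $\omega(t+r)-\omega(t-r)$ with respect to $r$ is $\omega'(r+t)-\omega'(r-t)\ge0$. So $\kappa$ is non-negative and increasing, and the first inequality follows. The function $q_i$ is even and increasing in $|y|$. Chebyshev's inequality for $\kappa(|y_i|)$ and $q_i(|y_i|)$ gives the second inequality.

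Now let $v_1,\ldots,v_n$ be real numbers with sum $1$. Up to a constant factor, $f_a(t+h)$ is the integral of $\exp(-\sum V_i(y_i+hv_i))$ over the hyperplane $\sum y_i=t$. As in \cite{B:L}, we differentiate twice under the integral sign at $h=0$. This gives
$$
W'(t)=\sum v_i\,\E_tV_i'(y_i),\qquad
W''(t)=\sum v_i^2\,\E_tV_i''(y_i)-\mathrm{Var}_t\Bigl(\sum v_iV_i'(y_i)\Bigr).
$$
We choose $v_i=\E_ty_i/t$ and discard the variance. By \eqref{eq:corr}
$$
t^2W''(t)\le(p-1)\sum(\E_ty_i)^2\,\E_tq_i(y_i)\le(p-1)\sum\E_ty_i\;\E_tV_i'(y_i)=(p-1)\,t\,W'(t),
$$
which is the assertion. $\quad\square$

\medskip
{\bf Proof of Theorem~\ref{thm:3}.} For $a'=0$ the function vanishes. Assume $a'\ne0$, put $W=-\ln f_{a'}$ and define
$$
\Lambda(z)=2\int_0^\infty e^{-W(t)-zt^p}\,dt,\qquad z\ge0.
$$
Then $\Lambda(0)=1$ and $f_{(x,a')}(0)=(c/x)\Lambda(x^{-p})$. By \eqref{eq:dens}
$$
N_p(x,a')^p-x^p=\frac{\Lambda(z)^{-p}-1}z,\qquad z=x^{-p}.
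$$
It is therefore enough to show that $\Lambda^{-p}$ is concave, since the right-hand side is then decreasing in $z$.

Fix $z>0$. Let $\langle\cdot\rangle$ denote the mean with respect to the probability density on $]0,\infty[$ proportional to $e^{-W(t)-zt^p}$. The derivative of $W(t)+zt^p$ is $t^{p-1}w(t)$, where $w(t)=W'(t)/t^{p-1}+pz$ is decreasing by Lemma~\ref{lem:logconvex}. Integration by parts gives
$$
\langle t^pw\rangle=1,\qquad\langle t^{2p}w\rangle=(p+1)\langle t^p\rangle.
$$
We apply Chebyshev's inequality to the increasing function $t^p$ and the decreasing function $w$, after weighting the measure by $t^p$. This gives $\langle t^{2p}w\rangle\langle t^p\rangle\le\langle t^{2p}\rangle\langle t^pw\rangle$, that is,
$$
(p+1)\langle t^p\rangle^2\le\langle t^{2p}\rangle.
$$
Since $\langle t^p\rangle=-\Lambda'/\Lambda$ and $\langle t^{2p}\rangle=\Lambda''/\Lambda$, we conclude that
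$$
(\Lambda^{-p})''=p\,\Lambda^{-p-2}\bigl((p+1)(\Lambda')^2-\Lambda\Lambda''\bigr)\le0.\quad\square
$$

\medskip
{\bf Proof of Theorem~\ref{thm:1}.} If $a$ has only one non-zero coordinate, then $A_p(a)=1<M_p$. We may therefore assume that $a_1\ge\cdots\ge a_n>0$ and $n\ge2$.

Suppose first that $a_1\le1/\sqrt2$. The numbers $s_i=a_i^{-2}$ satisfy $s_i\ge2$ and $\sum1/s_i=1$. Fourier inversion, H\"older's inequality and Theorem~\ref{thm:2} give
\begin{equation}\label{eq:Holder}
A_p(a)=\frac1{2\pi c}\int_{-\infty}^\infty\prod_{i=1}^n\gamma_p(a_it)\,dt\le\prod_{i=1}^nH_p(s_i)^{1/s_i}\le M_p.
\end{equation}
Equality requires that all $s_i=2$ and that $H_p(2)=M_p$. By Lemma~\ref{lem:const} this means $a=a^{(2)}$ and $p\ge p_0$. Conversely, \eqref{eq:Holder} shows that $A_p(a^{(2)})=H_p(2)$.

Suppose next that $a=(x,a')$ with $x>1/\sqrt2$, and put $b=|a'|$. Then $0<b<x$ and $x^2+b^2=1$. The vector $(b,a')$ has norm $\sqrt2\,b$, and none of its coordinates exceeds $b$. By the first case $N_p(b,a')\ge\sqrt2\,b/M_p$. Put $\theta=(\sqrt2/M_p)^p$, and note that $\theta\le2$ because $M_p\ge2^{1/2-1/p}$. Theorem~\ref{thm:3} now gives
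$$
N_p(a)^p\ge x^p-b^p+\theta b^p\ge\frac\theta2(x^p-b^p)+\theta b^p=\theta\,\frac{x^p+b^p}2.
$$
Since $p>2$ and $x\ne b$, the last expression is larger than
$$
\theta\left(\frac{x^2+b^2}2\right)^{p/2}=M_p^{-p}.
$$
Hence $A_p(a)=1/N_p(a)<M_p$.

Finally we use the local central limit theorem \cite[Theorem 19.1]{B:R}: for independent, identically distributed, centred random vectors with a bounded density and finite second moments, the densities of the normalized sums converge uniformly to the Gaussian density with the same covariance. Together with \eqref{eq:dens} and \eqref{eq:Csigma} it gives \eqref{eq:C}, and $C_p=M_p$ for $p<p_0$. $\quad\square$

\begin{rem}{\rm
Letting $p\to\infty$ in \eqref{eq:main}, we recover Ball's theorem. For $2<p<p_0$, Theorem~\ref{thm:1} gives the best constant independent of the dimension, but it does not identify the maximal section for each fixed $n$. We do not address that question, nor sections of higher codimension.}
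\end{rem}

\section{Sections of the complex ball}

In the complex case no estimate of oscillating integrals is needed, because the analogue of \eqref{eq:delay} can be integrated directly.

\medskip
{\bf Proof of Theorem~\ref{thm:4}.} Let $Z,Z_1,Z_2,\ldots$ be independent with the density $\tilde c\,e^{-|z|^p}$ on $\mathbb C$, where $\tilde c=1/(\pi\Gamma(1+2/p))$. Then $\E|Z|^{2k}=\Gamma((2k+2)/p)/\Gamma(2/p)$. Put $\tau^2=\E|Z|^2$, and let $g_a$ be the density of $\sum a_iZ_i$. As in \eqref{eq:dens} we have $A_p^{\mathbb C}(a)=g_a(0)/\tilde c$, and \eqref{eq:complex} takes the form
\begin{equation}\label{eq:goal}
\pi\tau^2g_a(0)<1.
\end{equation}
The local central limit theorem shows that $\pi\tau^2g_{a^{(n)}}(0)\to1$, which is the last assertion of the theorem.

The right-hand side of \eqref{eq:complex} equals $1$ for $p=2$, and it is strictly increasing in $p$ because $\psi$ is strictly increasing. This settles the case of a single non-zero coordinate. By rotation invariance we may then assume that all $a_i>0$ and $n\ge2$.

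The characteristic function of $Z$ at $\xi\in\mathbb R^2$ is
$$
\tilde\Phi(u)=\sum_{k=0}^\infty\tilde m_k\frac{(-u)^k}{k!},\qquad u=\frac{\tau^2|\xi|^2}4,\qquad\tilde m_k=\frac{\E|Z|^{2k}}{k!\,\tau^{2k}}.
$$
Here $\tilde m_0=\tilde m_1=1$ and
$$
\frac{\tilde m_{k+1}}{\tilde m_k}=\frac{2\,\Gamma((2k+4)/p)}{p\,\tau^2\,\Gamma(1+(2k+2)/p)}.
$$
As in Lemma~\ref{lem:Haus}, this is the moment sequence of a probability measure $\tilde\nu$ on $]0,1[$, now with density proportional to $r(1-r^{p/2})^{-2/p}$. Hence
\begin{equation}\label{eq:delay2}
\tilde\Phi'(u)=-\int_0^1\tilde\Phi(ru)\,d\tilde\nu(r).
\end{equation}
The derivatives of order three of $e^{-|z|^p}$ are integrable, so $\tilde\Phi(u)=O(u^{-3/2})$ as $u\to\infty$. For a vector $b$ with positive coordinates, Fourier inversion therefore gives
\begin{equation}\label{eq:inv}
\pi\tau^2g_b(0)=\int_0^\infty\prod_{j=1}^n\tilde\Phi(b_j^2u)\,du.
\end{equation}

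Let $a(i,r)$ be the vector obtained from $a$ by replacing $a_i$ with $\sqrt r\,a_i$. The function $\prod_j\tilde\Phi(a_j^2u)$ equals $1$ at $u=0$ and tends to $0$ at infinity. We integrate its derivative over $]0,\infty[$ and use \eqref{eq:delay2} and \eqref{eq:inv}. The result is
\begin{equation}\label{eq:identity}
1=\pi\tau^2\sum_{i=1}^na_i^2\int_0^1g_{a(i,r)}(0)\,d\tilde\nu(r).
\end{equation}
Fubini's theorem applies because $|\tilde\Phi|\le1$ and $n\ge2$.

Let $\chi$ be the density of $\sum_{j\ne i}a_jZ_j$. It is radial and log-concave, hence a non-constant decreasing function of $|z|$. For $0<r<1$ we get
$$
g_{a(i,r)}(0)=\E\chi(\sqrt r\,a_iZ)>\E\chi(a_iZ)=g_a(0).
$$
Inserting this in \eqref{eq:identity} and using $\sum a_i^2=1$, we obtain \eqref{eq:goal}. $\quad\square$

\begin{rem}{\rm
As $p\to\infty$, the right-hand side of \eqref{eq:complex} tends to $2$. We thus obtain a short proof of the polydisc slicing inequality of \cite{O:P}.}
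\end{rem}

\end{document}
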